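\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmintr}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remintr}{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Int}{Int}

\begin{document}

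\title{Bordered Legendrian open books and weak fillability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symplectic form of a weak filling is non-trivial on the
second homotopy group of the page of every bordered Legendrian open book in
the boundary. No semi-positivity or spin condition is needed. In particular,
every small bordered Legendrian open book obstructs weak fillings. The
corresponding case of the strong Weinstein conjecture is verified as well.
Furthermore, we construct weakly fillable, hence tight, contact manifolds that
contain a bordered Legendrian open book in every odd dimension from seven on.
In lower dimensions there are none.
\end{abstract}

\maketitle

\section{Introduction}

Eliashberg \cite{eli89} divided contact $3$-manifolds into tight and
overtwisted ones, and the method of filling by holomorphic discs
\cite{gro85,eli90} shows that the latter have no weak symplectic fillings.
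In higher dimensions this method was applied by Niederkr\"uger \cite{nie06} to
the plastikstufe, and by Massot--Niederkr\"uger--Wendl \cite{mnw13} to the more
general bordered Legendrian open books $N$. They exclude semi-positive weak
fillings whose symplectic form is exact on $N$.
Schmaltz--Suhr--Zehmisch \cite[Theorem 5.1.2]{ssz} showed that
semi-positivity can be traded for a condition on the second Stiefel--Whitney
class of the complement of the binding. They deduced that weakly fillable
contact manifolds are tight in the sense of Borman--Eliashberg--Murphy
\cite{bem15}. The purpose of this article is to find out which of these
hypotheses are needed.

Contact manifolds $(M,\xi=\ker\alpha)$ are closed, co-oriented and of dimension
$2n-1$. A compact symplectic manifold $(W,\Omega)$ with oriented boundary $M$ is
a {\bf weak filling} if
\begin{equation}\label{eq:weak}
\alpha\wedge\big(\tau\,\rmd\alpha+\Omega|_{TM}\big)^{n-1}>0
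\qquad\text{for all }\tau\geq0\,.
\end{equation}
Bordered Legendrian open books are recalled in Section \ref{subsec:blob}. Such
an open book is {\bf small} if it is contained in a ball.

\begin{thmintr}\label{thm:fill}
Let $(W,\Omega)$ be a weak filling of a contact manifold that contains a
bordered Legendrian open book with page $P$. Then $\Omega$ does not vanish on
$\pi_2(P)$.

In particular, a contact manifold that contains a bordered Legendrian open book
is never strongly fillable. It is not weakly fillable if the open book is small
or if $\pi_2(P)$ is a torsion group.
\end{thmintr}

Compared with \cite{mnw13,ssz}, both semi-positivity and the Stiefel--Whitney
condition are removed, and exactness on $N$ is weakened to a condition on
spheres in one page. It is asked in \cite[Section 1]{ssz} whether a weakly
fillable manifold can contain a bordered Legendrian open book that violates the
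spin condition. For small open books the answer is no.

Theorem \ref{thm:fill} is a special case of a result on cobordisms. A
{\bf directed symplectic cobordism} is a compact connected symplectic manifold
whose boundary consists of a concave contact type part $(M_-,\xi_-)$ and a part
$(M_+,\xi_+)$ that satisfies \eqref{eq:weak}. A {\bf null-homologous Reeb link}
is a non-empty finite collection of periodic Reeb orbits, possibly multiply
covered, whose homology classes add up to zero. The strong Weinstein conjecture
predicts such a link for every contact form.

\begin{thmintr}\label{thm:cob}
Let $(W,\Omega)$ be a directed symplectic cobordism. Assume that $M_+$ contains
a bordered Legendrian open book with page $P$ such that $\Omega$ vanishes on
$\pi_2(P)$. Then $M_-$ is non-empty, and every contact form for $\xi_-$ has a
null-homologous Reeb link.
\end{thmintr}

One would like to drop the remaining hypothesis, and one might even expect
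every contact manifold with a bordered Legendrian open book to be overtwisted.
Huang \cite{hua17} states the latter in dimension $5$. Both expectations fail.

\begin{thmintr}\label{thm:ex}
For every $n\geq4$ there is a weakly fillable, and hence tight, contact manifold
of dimension $2n-1$ that contains a bordered Legendrian open book.
\end{thmintr}

For $n\leq3$ the pages are intervals or surfaces with boundary, so that
$\pi_2(P)=0$. Hence, by Theorems \ref{thm:fill} and \ref{thm:ex},
\emph{a weakly fillable contact manifold of dimension $2n-1$ with a bordered
Legendrian open book exists if and only if $n\geq4$.}

The proof of Theorem \ref{thm:cob} follows the Bishop family as in
\cite{nie06,mnw13,ssz}, with two changes. Without exactness, Stokes' theorem
does not bound the energy of the discs. In Section \ref{sec:discs} we obtain a
bound from a local form of the reverse isoperimetric inequality of
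Groman--Solomon \cite{gs14} and Duval \cite{duv16}. Without orientations,
multisections give no information. In Section \ref{sec:count} we count modulo
two instead. We use the global Kuranishi charts of Abouzaid--McLean--Smith
\cite{ams21,ams24} and the single-valued perturbations proposed by Fukaya--Ono
\cite{fo97} and developed by Parker \cite{par13} and Bai--Xu \cite{bx22}. These
tools have been applied to Lagrangian boundary conditions in
\cite{rab24,hh25,bswx26}. The gluing, smoothing and transversality theorems are
quoted, not reproved; see Theorems \ref{thm:glue}, \ref{thm:smooth} and
\ref{thm:fop}.

The construction for Theorem \ref{thm:ex} occupies Sections \ref{sec:mono} and
\ref{sec:ex} and uses no holomorphic curves. Tightness then follows from
\cite[Theorem 1]{ssz}. We start from Seidel's observation \cite{sei08} that a
symplectomorphism can become trivial after an arbitrarily small non-exact
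deformation of the symplectic form. Murphy--Siegel \cite{ms18} used this
phenomenon to construct subflexible Weinstein domains. Our monodromy is a lift of
the Borromean braid. It is trivial after deformation, which provides the weak
filling. Before deformation it moves a certain Lagrangian submanifold by three
surgeries of the same sign, which provides the page $P$.

\begin{remintr}
Huang \cite{hua17} also states that plastikstufes imply overtwistedness, and
more generally so do bordered Legendrian open books whose page is the product
of a closed manifold and a surface. See \cite{cn21} for a discussion and an
independent proof for plastikstufes with toric core. The pages in
Theorem \ref{thm:ex} are not of this form. We do not decide whether a
\emph{small} bordered Legendrian open book implies overtwistedness. For filling
obstructions from the point of view of symplectic field theory we refer to
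\cite{zho26}.
\end{remintr}

\section{Holomorphic discs}\label{sec:discs}

\subsection{Legendrian open books}\label{subsec:blob}

Let $N\subset(M,\xi)$ be a compact connected $n$-dimensional submanifold with
non-empty boundary. Following \cite{mnw13}, a {\bf bordered Legendrian open
book} on $N$ consists of a non-empty closed submanifold $B\subset\Int N$ of
codimension $2$, the {\bf binding}, and a fibration
$\vartheta\co N\setminus B\to S^1$ with the following properties:
\begin{itemize}
\item $\vartheta$ is the angular coordinate on a tubular neighbourhood
$B\times D^2$ of $B$;
\item the fibres, called {\bf pages}, are Legendrian and transverse to
$\partial N$;
\item $T_pN\subset\xi_p$ holds precisely for $p\in B\cup\partial N$.
\end{itemize}
Put $N^*=N\setminus(B\cup\partial N)$. The homotopy sequence of $\vartheta$
shows that $\pi_2(P)\cong\pi_2(N^*)$ for a page $P$.

\subsection{The completed cobordism}

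We assume the situation of Theorem \ref{thm:cob} and fix a non-degenerate
contact form for $\xi_-$. Attach to $W$ a negative cylindrical end for a
constant multiple of this form, and attach the magnetic collar of
\cite[Section 4.2]{ssz} along $M_+$. We omit the deformation of
\cite[Section 4.3]{ssz}, which is the step that requires exactness. The result
is a symplectic manifold $(\hat W,\hat\Omega)$. Its boundary is again denoted by
$M_+$, and $\hat\Omega$ vanishes on $\pi_2(N^*)$.

By \cite[Sections 3, 4.2 and 5.2]{ssz}, which build on \cite{nie06,mnw13}, there
is a tame almost complex structure $J$, cylindrical on the end, with the
following properties.
\begin{enumerate}
\item[(J1)] $M_+$ is the regular zero set of a strictly plurisubharmonic
function $\varrho\leq0$ on a collar, $\xi_+=TM_+\cap JTM_+$, and $N^*$ is
totally real. Non-constant holomorphic spheres avoid the collar. A non-constant
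holomorphic disc with boundary on $N^*$ meets $M_+$ only along its boundary,
which is positively transverse to the pages.
\item[(J2)] There is a family of Fredholm regular {\bf Bishop discs}
$u_{\varepsilon,b}$ of Maslov index $2$, for $\varepsilon>0$ small and $b\in B$.
Their boundaries are the circles $\{b\}\times\{|z|=2\varepsilon\}$ in
$B\times D^2$. There is an open neighbourhood $U_B$ of $B$ in the collar such
that every simple disc with boundary on $N^*$ that meets $U_B$ is a
reparametrised Bishop disc.
\item[(J3)] There is an open neighbourhood $U_{\partial N}$ of $\partial N$ that
is met by no non-constant disc with boundary on $N^*$.
\end{enumerate}

Choose an embedded arc in the page $\vartheta^{-1}(1)$ that starts radially at a
point $b_o\in B$, does not return to $U_B$, and ends on $\partial N$. Denote its
interior by $\gamma$. We identify $\gamma$ with $(0,1)$ so that
$u_{\varepsilon,b_o}(1)=\varepsilon$. Fix a small $\varepsilon_0>0$ and put
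$u_0=u_{\varepsilon_0,b_o}$.

We consider nodal domains $S$ that consist of the closed unit disc $\D$ and trees
of spheres attached at interior points. Let $\MM$ be the {\bf moduli space} of
stable holomorphic maps $u\co S\to\hat W$ with
\begin{equation}\label{eq:bc}
u(\partial\D)\subset N^*\,,\quad u(1)\in\gamma\,,\quad
\vartheta\big(u(\rmi)\big)=\rmi\,,\quad\vartheta\big(u(-1)\big)=-1
\end{equation}
that, after smoothing the nodes, are homotopic to $u_0$ through maps
$(\D,\partial\D,1)\to(\hat W,N^*,\gamma)$. Put $\ev(u)=u(1)\in(0,1)$.

For $u\in\MM$ the map $\vartheta\circ u|_{\partial\D}$ is a diffeomorphism by
(J1), so the disc component is simple. Hence either $u$ is a Bishop disc without
bubbles, or $u(\D)$ is disjoint from $U_B\cup U_{\partial N}$. In the second case
$u(\partial\D)$ lies in the compact subset
$N_0=N\setminus(U_B\cup U_{\partial N})$ of $N^*$.

\subsection{The length of the boundary}

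Fix a Riemannian metric on $\hat W$. The letters $c$ and $C$ denote positive
constants that do not depend on $u$.

\begin{lem}\label{lem:length}
The length of $u|_{\partial\D}$ is uniformly bounded for $u\in\MM$.
\end{lem}

\begin{proof}
We may assume that $u(\D)$ avoids $U_B\cup U_{\partial N}$. First we bound the
area near $M_+$. Let $\{\varrho\geq-2\delta\}$ be contained in the collar. Choose
a convex function $\chi$ that vanishes on $(-\infty,-2\delta]$ and satisfies
$\chi'=1$ on $[-\delta,0]$. The $2$-form
$-\rmd\big(\rmd(\chi\circ\varrho)\circ J\big)$ is non-negative on complex lines,
and positive on those over $\{\varrho\geq-\delta\}$. On $N^*$ we have
$-\rmd\varrho\circ J=h\,\rmd\vartheta$ for a positive function $h$. Stokes'
theorem gives
\begin{equation}\label{eq:area}
\int_{\D\cap\{\varrho\circ u\geq-\delta\}}|\rmd u|^2
\leq C\int_{\partial\D}u^*(h\,\rmd\vartheta)\leq2\pi C\max_{N_0}h\,.
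\end{equation}

Let $d$ be the distance from $N$. For small $r>0$ the set
$O=\{0<d\leq r\}\setminus(U_B\cup U_{\partial N})$ lies in
$\{\varrho\geq-\delta\}$, and $d$ is smooth on $O$. In Fermi coordinates $d$ is
the norm of the normal component, which is a convex function with bounded
gradient. So the Hessian of $d$ is bounded from below on $O$. Let $g$ be a
non-decreasing function of $d$ that equals $d$ near $N$ and is constant for
$d\geq r$. Differentiating $u_x+Ju_y=0$ gives
$|\nabla_xu_x+\nabla_yu_y|\leq C|\rmd u|^2$. Therefore
\[
\Delta(g\circ u)\geq-C|\rmd u|^2\quad\text{on }u^{-1}(O)\,,
\]
and $\Delta(g\circ u)=0$ elsewhere in $\Int\D$. Since $N^*$ is totally real, the
outward normal derivative of $g\circ u$ along $\partial\D$ is at most
$-c\,|\partial_\theta u|$. Integrate over $\{|z|\leq s\}$ and let $s$ tend to $1$.
This yields
\[
c\cdot\operatorname{length}(u|_{\partial\D})\leq C\int_{u^{-1}(O)}|\rmd u|^2\,,
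\]
and the claim follows from \eqref{eq:area}.
\end{proof}

\subsection{Gromov compactness}

\begin{lem}\label{lem:energy}
The energy $E(u)=\int_Su^*\hat\Omega$ is uniformly bounded for $u\in\MM$.
\end{lem}

\begin{proof}
Let $\ell$ be a loop in $N^*$ with $\ell(1)\in\gamma$ that is homotopic to
$u_0|_{\partial\D}$ through loops of this kind. Let $a(\ell)$ be the integral of
$\hat\Omega$ over such a homotopy. Two homotopies form a torus in $N^*$, one of
whose generating circles lies in the arc $\gamma$. This torus is homologous in
$N^*$ to a sphere, so $a(\ell)$ is well defined. By Stokes' theorem,
$E(u)=E(u_0)+a(u|_{\partial\D})$ for a suitable orientation of the homotopy.

It remains to bound $a$ on the set of such loops in $N_0$ of length at most $L$,
where $L$ is given by Lemma \ref{lem:length}. Parametrised proportionally to arc
length, these loops form a $C^0$-precompact set. So each of them is $C^0$-close
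to one of finitely many among them. Join two close loops by short geodesics for a
metric on $N^*$ in which $\gamma$ is a geodesic. This homotopy has area at most
$CL$, which proves the bound.
\end{proof}

\begin{prop}\label{prop:compact}
If the curves in $\MM$ are not all contained in one compact subset of $\hat W$,
then $M_-$ has a null-homologous Reeb link. Otherwise
$\MM_0=\ev^{-1}[\varepsilon_0,1)$ is compact.
\end{prop}

\begin{proof}
Given the energy bound, the argument is that of \cite[Remark 4.4.1 and
Section 5.3]{ssz}. The boundaries of the curves in $\MM_0$ lie in a compact
subset of $N^*$. If the curves stay in a compact set, Gromov compactness
\cite{fz15} applies. Every non-constant disc in a limit has positive winding
number with respect to $\vartheta$, and no sphere touches $M_+$. So a limit has
only one disc component, and it belongs to $\MM_0$.

Replacing $\rme^s$ by another increasing function on the negative end changes
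$\hat\Omega$ by the differential of a $1$-form that vanishes near $M_+$. So Lemma
\ref{lem:energy} bounds the Hofer energy as well. A sequence that leaves all
compact sets has a subsequence converging to a holomorphic building
\cite{behwz03} with a non-trivial level in $\R\times M_-$. The lowest level has
only positive punctures. Its asymptotic orbits form the required link.
\end{proof}

The total period of this link is bounded in terms of the energy bound. That bound
is not affected by small perturbations of the contact form on $M_-$. As in
\cite[Section 5.2]{ssz}, the Arzel\`a--Ascoli theorem therefore reduces
Theorem \ref{thm:cob} to non-degenerate contact forms.

\section{Counting discs modulo two}\label{sec:count}

In this section we assume that all curves in $\MM$ lie in a relatively compact
open set $W_0\subset\hat W$, and we derive a contradiction. We adapt the charts
of \cite{ams21,ams24} to $\MM$. This is simpler than for general discs, because
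the disc component is parametrised and there are no boundary nodes.

\subsection{Framings}

Approximate $\hat\Omega$ by a rational form and rescale. This gives a closed
$2$-form $\Omega'$ with integral periods that tames $J$ near the closure of $W_0$.
By Lemma \ref{lem:energy} there is an integer $d$ larger than $\int_Su^*\Omega'$
for all $u\in\MM$. Regard $\D$ as a subset of $\CP^1$, and complete each domain
$S$ to a closed nodal curve $\hat S=S\cup(\CP^1\setminus\D)$. Fix a bump form
$\sigma\geq0$ of integral $1$ on $\CP^1\setminus\D$, and put
\[
\Theta_u=u^*\Omega'+\Big(d-\int_Su^*\Omega'\Big)\sigma\,.
\]
This bounded $2$-form on $\hat S$ has total integral $d$. Its integral over every
component is an integer.

Consider stable genus zero maps to $\CP^1\times\CP^d$ of bidegree $(1,d)$. The
component of degree one over $\CP^1$ is identified with $\CP^1$. Let $\BB$ be the
set of those maps whose nodes on this component lie in $\Int\D$, and whose second
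factor $f$ is not contained in a hyperplane. We denote such a map by $f$ and its
domain by $\hat S_f$. These maps are unobstructed. They have no automorphisms,
because $f$ is given by a complete linear system. So $\BB$ is a complex manifold
with a universal curve $\CC\to\BB$. The group $G=\mathrm{PU}(d+1)$ acts on both,
and $\dim_\R\BB=2\dim G$.

A {\bf framed map} is a pair $(f,u)$ with $f\in\BB$ and $u\co S_f\to\hat W$, such
that the degree of $f$ on each component is the integral of $\Theta_u$. Then
$f^*\OO(1)$ has a Hermitian metric with Chern form $\Theta_u$, unique up to a
constant factor. Let $f_0,\ldots,f_d$ be the homogeneous components of $f$. For
holomorphic $u$, and hence for nearby framed maps, the matrix
$\big(\int\langle f_i,f_j\rangle\,\Theta_u\big)$ is positive definite. Normalise
its determinant to be $1$, and denote its logarithm by $H(f,u)\in\rmi\fg$, where
$\fg$ is the Lie algebra of $G$.

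For $u\in\MM$ there is a holomorphic line bundle on $\hat S$ with the degrees
prescribed by $\Theta_u$, unique up to isomorphism. It has no base points and has
$d+1$ independent sections. The framings of $u$ are given by bases of sections,
and those with $H=0$ by orthonormal bases up to scale. As in \cite{ams21}, it
follows that $\MM$ is the quotient by $G$ of the space of framed curves with
$H=0$. The stabilisers are the finite automorphism groups of the stable maps. Let
$\TT_0$ be the compact preimage of $\MM_0$ in this space.

\subsection{The thickening}

Let $\CC^\circ\subset\CC$ consist of the points of the curves $S_f$ that are
neither nodes nor boundary points. Let $V$ be a finite-dimensional unitary
representation of $G$. Let $\nu$ be an equivariant complex linear map from $V$ to
the space of compactly supported sections, over $\CC^\circ\times\hat W$, of the
bundle of fibrewise $(0,1)$-forms with values in $T\hat W$. Consider triples
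$(f,u,e)$, where $(f,u)$ is a framed map satisfying \eqref{eq:bc}, $e\in V$, and
\begin{equation}\label{eq:thick}
\bar\partial_Ju+\nu(e)(\,\cdot\,,u)=0\,.
\end{equation}
The linearisation with respect to $u$ is a real linear Cauchy--Riemann operator
$D^1$. It acts on sections of $u^*T\hat W$ that match at the nodes and satisfy
the linearisation of \eqref{eq:bc}. Its index is $(n+2)-(n-1)-2=1$. Let $D^0$ be
the complex linear part of the differential operator $D^1$, acting on the same
space. Put $D^\tau=(1-\tau)D^0+\tau D^1$.

We choose $V$ such that $D^\tau+\nu$ is onto for all $\tau\in[0,1]$ at all points
of $\TT_0\times\{0\}$. This is possible for the following reasons. Each cokernel
is spanned by smooth forms supported in $\CC^\circ$, and these extend to
$\CC^\circ\times\hat W$. Surjectivity is an open condition, and $\TT_0$ is
compact. By the Peter--Weyl theorem, finitely many sections can be approximated
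by elements of a finite-dimensional representation.

Let $\TT$ be a small invariant open neighbourhood of $\TT_0\times\{0\}$ in the
space of solutions of \eqref{eq:thick}, with the Gromov topology. We may assume
that on $\TT$ all $D^\tau+\nu$ are onto, $H$ is defined and continuous, and the
stabilisers are finite and fall into finitely many conjugacy classes. We use the
gluing theorem in the following form.

\begin{thm}[Gluing]\label{thm:glue}
The map $\TT\to\BB$ is an equivariant $C^1_{\mathrm{loc}}$ fibre bundle. That is,
$\TT$ is covered by product charts over $\BB$, in which the transition maps and
the action are smooth along the fibres, with fibre derivatives that are
continuous in all variables. The kernels of $D^\tau+\nu$ form a $G$-vector bundle
over $\TT\times[0,1]$. Its restriction $\KK^1$ to $\tau=1$ is the vertical
tangent bundle.
\end{thm}

For closed curves see \cite[Appendix B]{par16}, \cite{swa21} and
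\cite[Section 6]{ams21}. For curves with boundary see \cite{fooo16,hh25}. The
last two references have Lagrangian boundary conditions, but the symplectic form
plays no role in the gluing analysis. As in \cite[Section 7]{ssz}, only interior
nodes are glued here. So \eqref{eq:bc} enters only as a fixed totally real
boundary condition, with finitely many point constraints, away from all necks.

\begin{thm}[{Lashof \cite{las79}, Abouzaid--McLean--Smith \cite[Section 4]{ams21}}]
\label{thm:smooth}
Let a compact Lie group $G$ act with finitely many orbit types on a
$C^1_{\mathrm{loc}}$ fibre bundle $\TT$ over a smooth $G$-manifold $\BB$, with
vertical tangent bundle $\KK^1$. Then there is a representation $V'$ such that
$\TT\times V'$ has the structure of a smooth $G$-manifold whose tangent bundle is
equivariantly isomorphic to $T\BB\oplus\KK^1\oplus V'$.
\end{thm}

After enlarging $V'$ we may assume that it is complex and faithful. Then
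\[
\UU=(\TT\times V'\times\fg)/G
\]
is a smooth effective orbifold. Let $\EE\to\UU$ be the orbibundle with fibre
$V\oplus V'\oplus(\fg\oplus\rmi\fg)$, which is a complex representation. It has
the continuous section
\[
s(f,u,e,e',X)=\big(e,\,e',\,X+H(f,u)\big)\,.
\]
The zero set of $s$ is an open neighbourhood of $\MM_0$ in $\MM$, and
$\dim\UU-\operatorname{rank}\EE=1$. The added factor $\fg$ compensates for the
orbit directions, and $\KK^1$ is isomorphic to the kernel bundle $\KK^0$ at
$\tau=0$. Hence
\begin{equation}\label{eq:tangent}
T\UU\cong T\BB\oplus\KK^0\oplus V'\,.
\end{equation}

\subsection{A normal complex structure}

Let $\FF$ be an orbibundle and let $\Gamma$ be a subgroup of the group of a
chart. Over the fixed point set of $\Gamma$, denote by $\check\FF^\Gamma$ the sum
of the non-trivial isotypic summands of $\FF$. A {\bf normal complex structure}
\cite[Section 2]{bx22} is a choice of invariant complex structures on all
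$\check\FF^\Gamma$ that is compatible with inclusions of subgroups and changes of
charts. An orbifold is normally complex if its tangent bundle has such a
structure. The complex bundle $\EE$ has one.

\begin{lem}\label{lem:nc}
The orbifold $\UU$ is normally complex.
\end{lem}

\begin{proof}
Choose a $J$-Hermitian metric on $\hat W$ and an invariant Hermitian metric on
$\CC$. Define a continuous invariant skew form on $\KK^0$ by
\[
\big((\zeta,e),(\zeta',e')\big)\longmapsto
\int_{S_f}\langle J\zeta,\zeta'\rangle+\langle\rmi e,e'\rangle\,,
\]
where the inner products are real. Let $\Gamma$ be a subgroup of the stabiliser
of a point of $\TT$. It acts on $\hat S_f$ by automorphisms over $\CP^1$, so it
fixes $\D$ pointwise. An element $(\zeta,e)$ of $(\check\KK^0)^\Gamma$ has average
zero under $\Gamma$. Consequently, $\zeta$ vanishes on all of $\D$. Then
$(J\zeta,\rmi e)$ satisfies the boundary conditions as well. It is annihilated by
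the complex linear operator $D^0+\nu$. So $(\check\KK^0)^\Gamma$ is a complex
vector space, and the skew form is non-degenerate on it.

The other two summands in \eqref{eq:tangent} are complex. So $T\UU$ carries a
continuous skew form that is non-degenerate on every $\check T\UU^\Gamma$. This is
an open condition, so the form can be taken to be smooth. Write it as
$\langle A\,\cdot\,,\cdot\,\rangle$ for a Riemannian metric on $\UU$. The
endomorphism $A$ commutes with all isotropy groups. It is invertible on each
$\check T\UU^\Gamma$, and there $A(-A^2)^{-1/2}$ is a complex structure. These
structures are compatible, because they are all obtained from $A$.
\end{proof}

\subsection{The count}

\begin{thm}[{Bai--Xu \cite[Theorem 1.1]{bx22}}]\label{thm:fop}
Let $\EE$ be a normally complex bundle over an effective normally complex
orbifold $\UU$ without boundary, with $\dim\UU-\operatorname{rank}\EE=1$. Let
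$\UU^*$ be the set of points with trivial isotropy. Every continuous section can
be approximated, uniformly on a given compact set, by a smooth section $s'$ that
is transverse to zero over $\UU^*$ and whose zero set in $\UU^*$ is closed in
$\UU$.
\end{thm}

Indeed, the theorem of Bai--Xu stratifies the zero set of $s'$ so that the strata
in the frontier of its part in $\UU^*$ have codimension at least two. In our case
they are empty. No orientation is involved.

\begin{proof}[{\bf Proof of Theorem \ref{thm:cob}}]
By Proposition \ref{prop:compact} and the paragraph following it, it suffices to
contradict the assumption of this section. That assumption holds automatically if
$M_-$ is empty.

The function $\ev$ extends continuously to $\UU$. The only zero of
$(s,\ev-\varepsilon_0)$ is the Bishop disc $u_0$, which lies in $\UU^*$. There are
no nodal curves near $u_0$, so there $\UU$ has a natural smooth structure. In this
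structure $u_0$ is a non-degenerate zero. This holds because $u_0$ is regular,
$\ev$ is a coordinate on the family $u_{\varepsilon,b_o}$, and $H$ identifies the
framings of $u_0$ modulo $G$ with $\rmi\fg$. Thus the local degree modulo two is
$1$. This degree does not depend on the smooth structure.

Let $O\subset\UU$ be a relatively compact open neighbourhood of $\MM_0$. The
section $s$ has no zeros on $\partial O\cap\{\ev\geq\varepsilon_0\}$. Approximate
$s$ on $\overline O$ by a section $s'$ as in Theorem \ref{thm:fop}. Approximate
$\ev$ by a smooth function $\ev'$ such that $\varepsilon_0$ is a regular value of
its restriction to the zero set of $s'$ in $\UU^*$. For sufficiently close
approximations,
\[
\{s'=0\}\cap\{\ev'\geq\varepsilon_0\}\cap\UU^*\cap O
\]
is a compact $1$-dimensional manifold. Its boundary is the set of zeros of
$(s',\ev'-\varepsilon_0)$ in $O$, all of which lie close to $u_0$. By the degree
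computation their number is odd, which is impossible.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:fill}}]
Apply Theorem \ref{thm:cob}, with $M_-=\emptyset$, to the component of $W$ that
contains the open book. In each of the three special cases $\Omega$ vanishes on
$\pi_2(P)$.
\end{proof}

\section{A fragile monodromy}\label{sec:mono}

From now on $k=n-2\geq2$ and $S^1=\R/\Z$. The notation of Sections
\ref{sec:discs} and \ref{sec:count} is no longer in force.

\subsection{The fibre}

For $z\in\C^{k-1}$ put $t=z\cdot z=\sum z_j^2$. Consider the smooth affine variety
\[
\big\{(x,y,z)\in\C\times\C\times\C^{k-1}\,\big|\,xy=t^2-1\big\}
\]
with the restriction $\lambda$ of the radial Liouville form of $\C^{k+1}$. Its
intersection with a generic large ball is a Liouville domain $\Sigma$ of dimension
$2k$. We take the ball so large that all compactly supported constructions below
take place in a compact set $\Sigma_0\subset\Int\Sigma$, the complement of a
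collar. The completion of $\Sigma$ is denoted by $\hat\Sigma$.

The group $G=\mathrm U(1)\times\mathrm O(k-1)$ acts by
$(x,y,z)\mapsto(\rme^{\rmi\psi}x,\rme^{-\rmi\psi}y,Az)$ and preserves $\lambda$.
The zero set of the moment map is
\[
\mathcal Z=\big\{|x|=|y|\,,\ z\in\C\cdot\R^{k-1}\big\}\,.
\]
The function $t$ identifies $\mathcal Z/G$ with the plane. The orbits are
$S^1\times S^{k-2}$, except over the three {\bf marked points} $-1,0,1$. Over
$\pm1$ the orbit is $Q=S^{k-2}$, and over $0$ it is $Q=S^1$.

For a path $c$ in the plane let $L_c\subset\mathcal Z$ be its preimage, cf.\
\cite{ks02}. Put $c_0=(-\infty,-1]$ and
\[
D=L_{c_0}\,,\qquad V_1=L_{[-1,0]}\,,\qquad V_2=L_{[0,1]}\,.
\]
Explicitly, $D$ is given by $y=\bar x$, $z\in\rmi\R^{k-1}$ and $|x|^2=|z|^4-1$.
The $V_i$ are given by $y=-\bar x$ and $|x|^2=1-|z|^4$, with $z$ imaginary for
$V_1$ and real for $V_2$. These are Lagrangian submanifolds on which $\lambda$
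vanishes. In particular, $D$ has Legendrian boundary and extends conically to
$\hat\Sigma$. Each $V_i$ is equivariantly diffeomorphic to the unit sphere
$S^k\subset\C\times\R^{k-1}$.

Apply the equivariant Weinstein neighbourhood theorem to $D$ at the marked point
$-1$, and to $V_2$ at $0$ and $1$. Near each exceptional orbit we obtain a model
$T^*Q\times\C^j$, with $j=2$ over $\pm1$ and $j=k-1$ over $0$. One factor of $G$
acts on $Q$, and the other acts on $\C^j$ by real orthogonal matrices. In this
model $\mathcal Z=Q\times\C\cdot\R^j$. The function $\zeta\cdot\zeta$, for
$\zeta\in\C^j$, is an orientation preserving topological coordinate on the plane,
smooth away from the marked point.

A {\bf finite path} joins two marked points. An {\bf infinite path} ends at a
marked point and agrees with $c_0$ near infinity. All paths are embedded and
smooth, have no marked point in their interior, and near an end point are rays in
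the coordinate $\zeta\cdot\zeta$. Near such a point
$L_c=Q\times\rme^{\rmi\psi}\R^j$, so $L_c$ is a smooth Lagrangian submanifold.

We will use the following fact repeatedly.
\begin{enumerate}
\item[(E)] On a $G$-manifold with connected and simply connected orbit space, a
closed invariant $1$-form that vanishes along the orbits has an invariant
primitive, unique up to a constant.
\end{enumerate}
Indeed, such primitives exist on tubes around the orbits, and their differences
define a \v{C}ech class on the orbit space. In particular, all $L_c$ are exact,
and isotopies of paths induce exact Lagrangian isotopies.

\subsection{The Borromean braid}

Choose small equivariant Weinstein neighbourhoods of $V_1$ and $V_2$ modelled on
$T^*S^k$. Let $\tau$ be the Dehn twist that moves a covector $p$ along the unit
speed geodesic flow for time $\pi\nu(|p|)$. Here $\nu$ is a function with small
support that equals $1$ near $0$. Near the zero section $\tau$ is the antipodal
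map, which is the action of an element of $G$. We obtain equivariant
symplectomorphisms $\tau_1$ and $\tau_2$ of $\Sigma$.

Every orbit in the zero set of the moment map on $T^*S^k$ meets the cotangent
bundle of a fixed great circle through $\C\times0$ and $0\times\R^{k-1}$. Hence the
image of a level $\{|p|=r\}$, $r>0$, in the orbit space is this great circle modulo
the antipodal map. The geodesic flow rotates it once in time $\pi$. So $\tau_1$ and
$\tau_2$ induce full twists of the plane about $[-1,0]$ and $[0,1]$, which are the
identity near the marked points. Let $\sigma_1$ and $\sigma_2$ be the
counterclockwise half twists about these segments. After replacing $\tau$ by its
inverse if necessary, $\tau_i$ induces $\sigma_i^2$.

Put $\beta=\sigma_1\sigma_2^{-1}$. The braid $\beta^3$ is pure. Its three linking
numbers are equal, since conjugation by $\beta$ permutes them cyclically. They are
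zero, since the exponent sum is zero. The pure braid group on three strands is
the product of $\langle\sigma_1^2,\sigma_2^2\rangle$ with its centre, which is
generated by the full twist. Comparing linking numbers, we find a word $\mathbf w$,
with exponent sum zero in each of its two letters, such that
$\mathbf w(\sigma_1^2,\sigma_2^2)=\beta^{-3}$. Define the {\bf monodromy}
\[
\phi=\mathbf w(\tau_1,\tau_2)\,.
\]
Since $H^1_c(T^*S^k)=0$, we have $\phi^*\lambda=\lambda+\rmd U$ for a function $U$
supported in $\Sigma_0$.

\subsection{Deforming the symplectic form}

\begin{prop}\label{prop:fragile}
There are a closed $2$-form $\eta$ on $\Sigma$, a constant $C$, and a smooth
family $\phi_\varepsilon$, $0\leq\varepsilon<\varepsilon_0$, of symplectomorphisms
of $\omega_\varepsilon=\rmd\lambda+\varepsilon\eta$ with the following properties.
They are supported in $\Sigma_0$, and $\phi_0=\phi$. For $\varepsilon>0$ the map
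$\phi_\varepsilon$ is the time-one map of a Hamiltonian function that is supported
in $\Sigma_0\times(0,1)$ and bounded in absolute value by $C$.
\end{prop}

\begin{proof}
Let $\chi$ be a function of $\operatorname{Re}t$ that equals $0$ for
$\operatorname{Re}t\leq-1/2$ and $1$ for $\operatorname{Re}t\geq1/2$. Since $x$
vanishes only where $t=\pm1$, the form
\[
\eta=\rmd\chi\wedge\rmd\arg x
\]
is smooth and closed. It has the $\mathrm U(1)$-invariant primitives
$\chi\,\rmd\arg x$ near $V_1$ and $(\chi-1)\,\rmd\arg x$ near $V_2$. By Moser's
argument, for small $\varepsilon$ the two Weinstein neighbourhoods deform smoothly
to $\mathrm U(1)$-equivariant symplectic embeddings into
$(\Sigma,\omega_\varepsilon)$. Denote the images of the zero sections by
$V_i^\varepsilon$ and the corresponding Dehn twists by $\tau_i^\varepsilon$. Put
$\phi_\varepsilon=\mathbf w(\tau_1^\varepsilon,\tau_2^\varepsilon)$.

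With respect to $\omega_\varepsilon$ the circle action has the moment map
\[
\mu_\varepsilon=\tfrac12\big(|x|^2-|y|^2\big)+\varepsilon\chi\,.
\]
This function is constant on each of the connected invariant Lagrangian
submanifolds $V_i^\varepsilon$. The fixed points of the circle action form the set
$\{x=y=0,\ t=\pm1\}$. By continuity in $\varepsilon$, the sphere $V_1^\varepsilon$
contains fixed points with $t=-1$, and $V_2^\varepsilon$ contains fixed points with
$t=1$. Hence $\mu_\varepsilon$ equals $0$ on $V_1^\varepsilon$ and $\varepsilon$ on
$V_2^\varepsilon$. So the two spheres are disjoint for $\varepsilon>0$.

Now replace $\nu(r)$ by $\nu(r/\delta)$ for $\delta\in(0,1]$. The resulting isotopy
of Dehn twists is generated by $\pm h(|p|/\delta)$, where
$h(r)=\pi\int_r^\infty s\,\nu'(s)\,\rmd s$. This function is smooth and compactly
supported, and it is bounded independently of $\delta$. For fixed $\varepsilon>0$
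and small $\delta$ the two twists have disjoint supports. Then they commute, and
$\mathbf w$ evaluates to the identity. So varying $\delta$ gives a Hamiltonian
isotopy from the identity to $\phi_\varepsilon$. Its Hamiltonian function is bounded
by $\max|h|$ times the length of $\mathbf w$. Reparametrise time so that it vanishes
near both ends of the time interval.
\end{proof}

\subsection{A Lagrangian cobordism}

We give $T^*\R$ the coordinates $(\theta,\rho)$, and we give $\hat\Sigma\times T^*\R$
the Liouville form $\lambda+\rho\,\rmd\theta$. Let $c$ be an infinite path and $v$ a
finite path that meet only in a common end point. Denote by $c\#v$ the infinite path
that follows $c$, passes this point keeping it on the left, and continues along $v$.

The next lemma is the trace of Lagrangian surgery, due to Polterovich \cite{pol91}
and Biran--Cornea \cite[Section 6.1]{bc13}. We include the proof to keep track of the
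symmetry and of the position of the ends.

\begin{lem}\label{lem:trace}
After isotopies of $c$ and $v$ near their common end point, there is a properly
embedded invariant Lagrangian submanifold of $\hat\Sigma\times T^*\R$, contained in
$\mathcal Z\times T^*\R$, with the following properties. Its orbit space is connected
and simply connected. It equals $L_c\times\{\rho=0\}$ for $\theta\ll0$ and outside
$\Sigma_0$, and it equals $L_{c\#v}\times\{\rho=0\}$ for $\theta\gg0$. Its only other
end is of the form $L_v\times\{\theta_0\}\times[\rho_0,\infty)$.
\end{lem}

\begin{proof}
We may assume that $L_c=Q\times\R^j$ and $L_v=Q\times\rmi\R^j$ in the local model.
Identify $T^*\R$ symplectically with $\C$ by
\[
\theta=-\frac{\operatorname{Re}\zeta'+\operatorname{Im}\zeta'}{\sqrt2}\,,\qquad
\rho=\frac{\operatorname{Im}\zeta'-\operatorname{Re}\zeta'}{\sqrt2}\,.
\]
The Lagrangian submanifolds $L_c\times\R$ and $L_v\times\rmi\R$ intersect only in
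$Q\times0$. Near this set they are $Q\times\R^{j+1}$ and $Q\times\rmi\R^{j+1}$.

Let $\ell$ be an embedded curve in the closed first quadrant of $\C$ that avoids the
origin and agrees with the two half-axes outside a small disc. Replace the union of
the two submanifolds near $Q\times0$ by the Lagrangian handle
\[
Q\times\big\{\ell(s)\,w\,\big|\,s\in\R\,,\ w\in S^j\subset\R^{j+1}\big\}\,.
\]
On the resulting submanifold, $0$ is a regular value of $\theta$. The zero level is
$L_{c\#v}\times\{\rho=0\}$, because $\ell^2$ runs from the positive to the negative
real axis through the upper half-plane. We keep the half $\{\theta\leq0\}$. Its orbit
space consists of two quadrants joined by a strip, so it is contractible.

Near $\theta=0$ this half is the suspension of an exact isotopy $L^\theta$ with
$L^0=L_{c\#v}$. Let $\kappa\leq0$ be a non-decreasing function with
$\kappa(\theta)=\theta$ for $\theta\leq-\delta$ and $\kappa(\theta)=0$ for
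$\theta\geq0$, where $\delta>0$ is small. Over $\theta\geq-\delta$ use the suspension
of $L^{\kappa(\theta)}$ instead. Outside $\Sigma_0$, and along the end that comes from
$L_c$, the submanifold is now $L_c\times\{\rho=\kappa\kappa'\}$. Apply the
symplectomorphism $\rho\mapsto\rho-\kappa(\theta)\kappa'(\theta)$.

The remaining end is the product of $L_v$ with the ray
$\{\rho=-2\theta,\ \theta\ll0\}$. Bend this ray inside $\{\rho>0\}$ until it is
vertical.
\end{proof}

\begin{prop}\label{prop:cob}
There is a connected, properly embedded Lagrangian submanifold
$T\subset\hat\Sigma\times T^*[0,1]$ with the following properties.
\begin{enumerate}
\item[(i)] $T$ equals $D\times\{\rho=0\}$ near $\theta=0$ and outside $\Sigma_0$. It
equals $\phi^{-1}(D)\times\{\rho=0\}$ near $\theta=1$.
\item[(ii)] The other ends of $T$ are $A_i\times\{\theta_i\}\times[\rho_0,\infty)$ for
$i=0,1,2$. Here $A_i\subset\Sigma_0$ are closed exact Lagrangian submanifolds, and the
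$\theta_i\in(0,1)$ are distinct.
\item[(iii)] On $T$ we have $\lambda+\rho\,\rmd\theta=\rmd g$, for a function $g$ that
vanishes outside $\Sigma_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $v=[-1,0]$. The half twist $\sigma_2$ fixes $c_0$, and $\sigma_1c_0$ is isotopic to
$c_0\#v$. So $\beta c_0\simeq c_0\#v$. As $\beta$ preserves the orientation of the
plane, we obtain
\[
\beta^{i+1}c_0\simeq(\beta^ic_0)\#(\beta^iv)\,,\qquad i=0,1,2\,.
\]
Moreover, $\phi^{-1}(D)$ is the preimage of a path isotopic to $\beta^3c_0$.

Concatenate the three traces from Lemma \ref{lem:trace} with suspensions of the
intermediate isotopies of paths. By (E) these isotopies are exact, and their generating
functions can be taken to vanish outside $\Sigma_0$. Rescale $\theta$ and $\rho$
inversely to each other so that the result lies over $[0,1]$. This gives (i) and (ii).

The orbit space $T/G$ is connected and simply connected. The manifold $T$ is connected
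as well, because it contains a connected orbit over the marked point $0$. By (E) the
Liouville form has an invariant primitive $g$ on $T$. Outside $\Sigma_0$ the form
vanishes on $T$, and this part of $T$ has connected orbit space. So we can normalise $g$
to vanish there.
\end{proof}

\section{Weakly fillable examples}\label{sec:ex}

The contact manifold of Theorem \ref{thm:ex} is a higher-dimensional spinal open book,
cf.\ \cite{lvw18}. It has fibre $\Sigma$ and a $4$-dimensional base. The base is chosen
so that the manifold contains a large piece of the product of $T^*S^1$ with the open
book of $\phi$.

\subsection{The base}

On $\C\times T^*S^1$ we use the Liouville form $\rho\,\rmd\theta+p\,\rmd\varphi$. Here
$w\in\C$, $\rho=\pi|w|^2$ and $\theta=\arg w/2\pi$, and $(\varphi,p)$ are coordinates on
$T^*S^1$.

\begin{lem}\label{lem:base}
There is a $4$-dimensional Liouville domain $(Z,\lambda_Z)$ that contains
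$\{\rho\leq1,\ |p|\leq5\}$, such that $Y=\partial Z$ contains
$Y_0=\{\rho=1,\ |p|\leq5\}$ and such that $\theta|_{Y_0}$ extends to a smooth map
$b\co Y\to S^1$.
\end{lem}

\begin{proof}
Enlarge the given set to a torus-invariant Liouville domain in $\C\times T^*S^1$ whose
boundary contains $Y_0$. The complement of $Y_0$ in this boundary consists of two solid
tori, whose meridians are the $\theta$-circles. In each of them choose a Legendrian knot
homologous to the core.

The map $\theta$ extends from the boundary of the solid torus to the complement of the
knot, with degree $\pm1$ on the meridian of the knot. So there is a unique framing of the
knot on whose longitude the extension has degree zero. Measure the contact framing against
this one. A stabilisation lowers it by $1$. A connected sum with a Legendrian
right-handed trefoil of Thurston--Bennequin invariant $1$ in a Darboux ball raises it by
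$2$, see \cite{eh03}. So we can arrange that it equals $+1$.

Attach Weinstein handles \cite{wei91} along both knots. The longitudes of degree zero
become the meridians of the surgery tori. Hence the map extends over these.
\end{proof}

Write $\lambda_Z=R\,\alpha_Y$ on the part $(0,\infty)\times Y$ of the completion of $Z$,
and put $R=0$ on the skeleton. We extend $b$ to $(0,\infty)\times Y$ independently of $R$.
For $K>0$ the domain $Z_K=\{R\leq K\}$ contains $\{\rho\leq K,\ |p|\leq5K\}$. On this set
$R\leq\max(\rho,|p|/5)$. Where $|p|\leq5\rho$ and $\rho>0$, we have $R=\rho$ and
$b=\theta$.

\subsection{The contact manifold}

Let
\[
E_\varepsilon=\Sigma\times[0,1]\big/(q,1)\sim(\phi_\varepsilon(q),0)
\]
be the mapping torus of $\phi_\varepsilon$, with projection $\theta$ to $S^1$. Pull it
back by $b$ to the collar $\{K/2\leq R\leq K\}$ of $Z_K$. Outside $\Sigma_0$ this bundle
is trivial, and we extend that part by $Z_K\times(\Sigma\setminus\Sigma_0)$. The union
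$X_\varepsilon$ is locally a product and carries the symplectic form
\[
\Omega_\varepsilon=\rmd\lambda_Z+\omega_\varepsilon\,.
\]
Let $M_\varepsilon$ be its outer boundary $\{R=K\}\cup(Z_K\times\partial\Sigma)$. We round
the corner inside $\{R>K/2\}\times(\Sigma\setminus\Sigma_0)$ by a convex curve in the plane
of the two collar coordinates. This is a closed manifold of dimension $2k+3=2n-1$.

Choose a function $F$ on $\Sigma\times[0,1]$, supported over $\Sigma_0$, such that:
\begin{itemize}
\item $F=0$ near $\theta=0$, and $F=U$ near $\theta=1$;
\item $\lambda+\rmd F$ vanishes on each $A_i\times\{\theta_i\}$.
\end{itemize}
The second condition can be met because the $A_i$ are exact. The form
$\lambda_E=\lambda+\rmd F$ descends to $E_0$. So $\Lambda=\lambda_Z+\lambda_E$ is a
primitive of $\Omega_0$ on $X_0$. On $\{R=K\}$ we have
\[
\Lambda\wedge(\rmd\Lambda)^{k+1}=(k+1)K\,\big(K\alpha_Y+\partial_\theta F\,\rmd b\big)
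\wedge\rmd\alpha_Y\wedge(\rmd\lambda)^k\,,
\]
which is positive for large $K$. Outside $\Sigma_0$ the Liouville vector field of $\Lambda$
is the sum of those of the two factors. So it points outwards along all of $M=M_0$, and
$\alpha=\Lambda|_{TM}$ is a contact form.

Below we require $K$ to be large in terms of $F$, $T$, $b$ and the constant $C$ of
Proposition \ref{prop:fragile}. None of these conditions depends on $\varepsilon$, and we
fix such a $K$.

\subsection{The weak filling}

\begin{prop}\label{prop:filling}
The contact manifold $(M,\ker\alpha)$ is weakly fillable.
\end{prop}

\begin{proof}
Let $\varepsilon>0$. The Hamiltonian isotopy from Proposition \ref{prop:fragile}
trivialises the bundle $E_\varepsilon$, by a map that is the identity outside $\Sigma_0$.
In this trivialisation the form $\omega_\varepsilon$ becomes
$\omega_\varepsilon+\rmd(H\,\rmd\theta)$. Here $H$ is a function on $\Sigma\times S^1$,
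supported over $\Sigma_0$, with $|H|\leq C$.

Let $\kappa(R)$ equal $0$ for $R\leq K/4$ and $1$ for $R\geq K/2$, with $|\kappa'|\leq8/K$.
On $Z_K\times\Sigma$ put
\[
\Omega=\rmd\lambda_Z+\omega_\varepsilon+\rmd\big(\kappa(R)\,H(q,b)\,\rmd b\big)\,.
\]
The term $\kappa\,\rmd_\Sigma H\wedge\rmd b$ has square zero and odd degree along $\Sigma$.
So it does not contribute to the top power. Where $R>0$ we obtain
\[
\Omega^{k+2}=(k+2)(k+1)\,R\,\rmd R\wedge\big(\alpha_Y+\kappa'H\,\rmd b\big)
\wedge\rmd\alpha_Y\wedge\omega_\varepsilon^k\,.
\]
As $|\kappa'H|\leq8C/K$, the form $\Omega$ is symplectic for large $K$, independently of
$\varepsilon$. After rounding the corner, $(Z_K\times\Sigma,\Omega)$ has boundary
$M_\varepsilon$. Near this boundary it agrees with $(X_\varepsilon,\Omega_\varepsilon)$.

The oriented manifolds $M_\varepsilon$ and the forms $\Omega_\varepsilon$ depend smoothly on
$\varepsilon\in[0,\varepsilon_0)$. Identify $M_\varepsilon$ with $M$ by a smooth family of
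diffeomorphisms. Then $\Omega|_{TM}=\rmd\alpha+\eta_\varepsilon$, where
$\eta_\varepsilon\to0$ uniformly as $\varepsilon\to0$. Hence
\[
\alpha\wedge\big(\tau\,\rmd\alpha+\Omega|_{TM}\big)^{n-1}
=(1+\tau)^{n-1}\,\alpha\wedge\Big(\rmd\alpha+\frac{\eta_\varepsilon}{1+\tau}\Big)^{n-1}
\]
is positive for all $\tau\geq0$, provided $\varepsilon>0$ is small.
\end{proof}

\subsection{The bordered Legendrian open book}

Repeat the construction of $(M,\alpha)$ with the disc $\{\rho\leq K\}\subset\C$ in place of
$Z_K$ and with $b=\theta$. We obtain a contact manifold $(M',\alpha')$ of dimension $2k+1$,
the open book with page $\Sigma$ and monodromy $\phi$. Near its binding it equals
\[
\{\rho<K/2\}\times\partial\Sigma\,,\qquad\alpha'=\rho\,\rmd\theta+\lambda|_{T\partial\Sigma}\,.
\]
By the properties of $R$ listed after Lemma \ref{lem:base}, the part of $M$ over
$\{\rho\leq K,\ |p|\leq2K\}$ is
\begin{equation}\label{eq:product}
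M'\times S^1\times[-2K,2K]\,,\qquad\alpha=\alpha'+p\,\rmd\varphi\,.
\end{equation}

Let $\hat E$ be the mapping torus of $\phi$ on $\hat\Sigma$. The manifold $M'$ is a
hypersurface in
\[
\big(\{\rho\geq K/2\}\times\hat E\big)\cup\big(\C\times(\hat\Sigma\setminus\Sigma_0)\big)\,,
\qquad\Lambda'=\rho\,\rmd\theta+\lambda_E\,.
\]
The derivative of $\rho$ along the Liouville vector field is $\rho+\partial_\theta F$, which
is positive on $\{\rho\geq K/2\}$ for large $K$. So the Liouville flow identifies the closed
region outside $M'$ with the half symplectisation $\big([1,\infty)\times M',\,r\alpha'\big)$.

Put $a=2K$. Translate the cobordism $T$ of Proposition \ref{prop:cob} by $a$ in the
$\rho$-direction. By (i) it closes up to a connected Lagrangian submanifold $L$ of
$\{\rho\geq K/2\}\times\hat E$. For large $K$ we have $\rho\geq K$ on $L$. So $L$ is properly
embedded in $[1,\infty)\times M'$.

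\begin{lem}\label{lem:L}
There is a map $\vartheta_0\co L\to S^1$ with $r\alpha'|_{TL}=a\,\rmd\vartheta_0$. For large
$r$ the submanifold $L$ is the disjoint union of
\begin{enumerate}
\item[(a)] the cone over a non-empty closed Legendrian submanifold $A\subset M'$ that is
disjoint from the binding of $M'$, and
\item[(b)] the set $\big\{(r,w,q)\,\big|\,\pi|w|^2=a/r\,,\ q\in\partial D\big\}$, on which
$\vartheta_0=\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
On the translate of $T$ we have $\Lambda'=a\,\rmd\theta+\rmd(g+F)$. The form $\lambda+\rmd F$
vanishes on $D$ near $\theta=0$. It also vanishes on $\phi^{-1}(D)$ near $\theta=1$, where it
equals $\phi^*\lambda$. So $g+F$ is locally constant at both ends. It is zero there, because
every component of $D$ leaves $\Sigma_0$. Hence $g+F$ descends to $L$, and we put
$\vartheta_0=\theta+(g+F)/a$.

The form $\Lambda'$ vanishes on the Lagrangian submanifold
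$A_i\times\{\theta_i\}\times[K,\infty)$. So this submanifold is tangent to the Liouville vector
field, and it is the cone over the Legendrian submanifold $A_i\times\{\theta_i\}\times\{K\}$ of
$M'$. This gives (a). The remaining end of $L$ is the product of the circle $\{\rho=a\}$ with the
conical end of $D$. The Liouville flow scales $\rho$ and the collar coordinate of $\hat\Sigma$ by
the same factor, which gives (b).
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:ex}}]
In view of Proposition \ref{prop:filling} it remains to find a bordered Legendrian open book in
the region \eqref{eq:product}. Consider the map
\[
L\times S^1\longrightarrow M'\times S^1\times(0,2K]\,,\qquad
\big((r,m),\varphi\big)\longmapsto\big(m,\varphi,a/r\big)\,.
\]
It is an embedding, because the coordinate $p=a/r$ determines $r$. Denote its image by $N^*$,
which is connected and has dimension $k+2=n$. On $N^*$ we have
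\[
\alpha=\frac1r\,r\alpha'+\frac ar\,\rmd\varphi=p\,\rmd\vartheta\,,\qquad
\text{where }\vartheta=\vartheta_0+\varphi\,.
\]
Rotation in $\varphi$ trivialises $\vartheta$. So $\vartheta$ is a fibration whose fibres are
Legendrian copies of $L$, and $\alpha$ vanishes nowhere on $TN^*$.

Let $N$ be the closure of $N^*$. It is compact and is obtained by adding points with $p=0$. We
describe it at the two kinds of ends from Lemma \ref{lem:L}.

At the ends of type (a) we have $N=A\times S^1\times[0,p_0)$. This is a smooth manifold with
boundary $A\times S^1\times\{0\}$. The map $\vartheta_0$ is locally constant there. So $\vartheta$
extends to the boundary, and its fibres are transverse to the boundary. The form
$\alpha|_{TN}=p\,\rmd\varphi$ vanishes exactly on $\partial N$.

At the end of type (b) we have
\[
N=\big\{(w,q,\varphi,p)\,\big|\,q\in\partial D\,,\ p=\pi|w|^2\big\}\,.
\]
This is a smooth disc bundle over $B=\{0\}\times\partial D\times S^1\times\{0\}$. The form
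$\alpha|_{TN}=\pi|w|^2(\rmd\theta+\rmd\varphi)$ vanishes exactly on $B$. The map
$\vartheta=\theta+\varphi$ is the angle of the fibre coordinate $w\,\rme^{2\pi\rmi\varphi}$.

The sets $B$ and $\partial N$ are non-empty and disjoint from each other and from $N^*$. So
$(B,\vartheta)$ is a bordered Legendrian open book on the embedded submanifold $N\subset M$.
Finally, $M$ is tight by \cite[Theorem 1]{ssz}.
\end{proof}

The sphere demanded by Theorem \ref{thm:fill} is visible in the construction. One of the three
paths $\beta^iv$ joins $-1$ to $1$. The corresponding $A_i$ is diffeomorphic to
$S^2\times S^{k-2}$, and $\eta$ has integral $\pm2\pi$ over the first factor. The other two $A_i$
are spheres $S^k$. As they are boundary components of the page, the page is not the product of a
closed manifold and a surface.

\begin{thebibliography}{99}

\bibitem{ams21} {\sc M. Abouzaid, M. McLean, I. Smith},
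Complex cobordism, Hamiltonian loops and global Kuranishi charts, arXiv:2110.14320.

\bibitem{ams24} {\sc M. Abouzaid, M. McLean, I. Smith},
Gromov--Witten invariants in complex and Morava-local $K$-theories, arXiv:2307.01883.

\bibitem{bswx26} {\sc S. Bai, E. Shelukhin, Y. Wang, G. Xu},
A proof of the Arnold--Givental conjecture, arXiv:2608.27242.

\bibitem{bx22} {\sc S. Bai, G. Xu},
A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants,
arXiv:2201.02688.

\bibitem{bc13} {\sc P. Biran, O. Cornea},
Lagrangian cobordism. I, \textit{J. Amer. Math. Soc.} {\bf 26} (2013), 295--340.

\bibitem{bem15} {\sc M. S. Borman, Y. Eliashberg, E. Murphy},
Existence and classification of overtwisted contact structures in all dimensions,
\textit{Acta Math.} {\bf 215} (2015), 281--361.

\bibitem{behwz03} {\sc F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder},
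Compactness results in symplectic field theory, \textit{Geom. Topol.} {\bf 7} (2003), 799--888.

\bibitem{cn21} {\sc R. Chiang, K. Niederkr\"uger-Eid},
An overtwisted convex hypersurface in higher dimensions, arXiv:2105.02826.

\bibitem{duv16} {\sc J. Duval},
On a result by Y. Groman and J. P. Solomon, \textit{Math. Ann.} {\bf 364} (2016), 1361--1363.

\bibitem{eli89} {\sc Y. Eliashberg},
Classification of overtwisted contact structures on $3$-manifolds,
\textit{Invent. Math.} {\bf 98} (1989), 623--637.

\bibitem{eli90} {\sc Y. Eliashberg},
Filling by holomorphic discs and its applications, in: \textit{Geometry of Low-Dimensional
Manifolds, Vol.~2}, London Math. Soc. Lecture Note Ser. {\bf 151} (1990), 45--67.

\bibitem{eh03} {\sc J. B. Etnyre, K. Honda},
On connected sums and Legendrian knots, \textit{Adv. Math.} {\bf 179} (2003), 59--74.

\bibitem{fz15} {\sc U. Frauenfelder, K. Zehmisch},
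Gromov compactness for holomorphic discs with totally real boundary conditions,
\textit{J. Fixed Point Theory Appl.} {\bf 17} (2015), 521--540.

\bibitem{fooo16} {\sc K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono},
Exponential decay estimates and smoothness of the moduli space of pseudoholomorphic curves,
arXiv:1603.07026.

\bibitem{fo97} {\sc K. Fukaya, K. Ono},
Floer homology and Gromov--Witten invariant over integer of general symplectic manifolds --
summary, Proceedings of the Last Taniguchi Conference (1997).

\bibitem{gs14} {\sc Y. Groman, J. P. Solomon},
A reverse isoperimetric inequality for $J$-holomorphic curves,
\textit{Geom. Funct. Anal.} {\bf 24} (2014), 1448--1515.

\bibitem{gro85} {\sc M. Gromov},
Pseudoholomorphic curves in symplectic manifolds, \textit{Invent. Math.} {\bf 82} (1985), 307--347.

\bibitem{hh25} {\sc A. Hirschi, K. Hugtenburg},
Open-closed Deligne--Mumford field theories: geometric foundations, arXiv:2501.04687.

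\bibitem{hua17} {\sc Y. Huang},
On plastikstufe, bordered Legendrian open book and overtwisted contact structures,
\textit{J. Topol.} {\bf 10} (2017), 720--743.

\bibitem{ks02} {\sc M. Khovanov, P. Seidel},
Quivers, Floer cohomology, and braid group actions,
\textit{J. Amer. Math. Soc.} {\bf 15} (2002), 203--271.

\bibitem{las79} {\sc R. Lashof},
Stable $G$-smoothing, in: \textit{Algebraic Topology, Waterloo 1978},
Lecture Notes in Math. {\bf 741}, Springer (1979), 283--306.

\bibitem{lvw18} {\sc S. Lisi, J. Van Horn-Morris, C. Wendl},
On symplectic fillings of spinal open book decompositions I: Geometric constructions,
arXiv:1810.12017.

\bibitem{mnw13} {\sc P. Massot, K. Niederkr\"uger, C. Wendl},
Weak and strong fillability of higher dimensional contact manifolds,
\textit{Invent. Math.} {\bf 192} (2013), 287--373.

\bibitem{ms18} {\sc E. Murphy, K. Siegel},
Subflexible symplectic manifolds, \textit{Geom. Topol.} {\bf 22} (2018), 2367--2401.

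\bibitem{nie06} {\sc K. Niederkr\"uger},
The plastikstufe -- a generalization of the overtwisted disk to higher dimensions,
\textit{Algebr. Geom. Topol.} {\bf 6} (2006), 2473--2508.

\bibitem{par16} {\sc J. Pardon},
An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves,
\textit{Geom. Topol.} {\bf 20} (2016), 779--1034.

\bibitem{par13} {\sc B. Parker},
Integral counts of pseudo-holomorphic curves, arXiv:1309.0585.

\bibitem{pol91} {\sc L. Polterovich},
The surgery of Lagrange submanifolds, \textit{Geom. Funct. Anal.} {\bf 1} (1991), 198--210.

\bibitem{rab24} {\sc M. Rabah},
Fukaya algebra over $\Z$, arXiv:2411.14657.

\bibitem{ssz} {\sc W. Schmaltz, S. Suhr, K. Zehmisch},
Non-fillability of overtwisted contact manifolds via polyfolds,
\textit{Arnold Math. J.} {\bf 11} (2025). Numbering as in the version of 8 August 2024.

\bibitem{sei08} {\sc P. Seidel},
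Lectures on four-dimensional Dehn twists, in: \textit{Symplectic 4-Manifolds and Algebraic
Surfaces}, Lecture Notes in Math. {\bf 1938}, Springer (2008), 231--267.

\bibitem{swa21} {\sc M. Swaminathan},
Rel-$C^\infty$ structures on Gromov--Witten moduli spaces, arXiv:1910.12264.

\bibitem{wei91} {\sc A. Weinstein},
Contact surgery and symplectic handlebodies, \textit{Hokkaido Math. J.} {\bf 20} (1991), 241--251.

\bibitem{zho26} {\sc Z. Zhou},
Algebraic planar torsion in contact manifolds, arXiv:2603.06031.

\end{thebibliography}

\end{document}
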